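\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\mn}[1]{\|#1\|_{M^{3/2}}}
\newcommand{\brak}[1]{\langle #1\rangle}

\title{Uniqueness of the Oseen Vortex and of Locally Aligned Solutions of the 3d Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the 3d Navier-Stokes equations with large initial vorticity in the critical Morrey space of measures $M^{3/2}$, which contains vortex filaments. We prove that any datum in this space has at most one solution, bounded in $M^{3/2}$ and regular for $t>0$, whose vorticity is nearly unidirectional in small balls as $t\searrow0$. For the straight filament, this removes from the uniqueness criteria of Bedrossian and Golding the bound on vertical derivatives, the periodicity or decay along the filament, and the weighted Wiener algebra. It suffices that the horizontal vorticity be small along one sequence of times. We also show, with no smallness assumption, that the Oseen vortex is the only regular axisymmetric or helical solution issuing from a straight filament. Finally, we construct solutions in the uniqueness class for all locally aligned data, including $C^1$ filaments of arbitrary circulation. The proofs use a blow-up argument at the initial time and, in the axisymmetric case, a Lyapunov functional.
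\end{abstract}

\tableofcontents

\section{Introduction}

The vorticity of a viscous incompressible fluid filling $\R^3$ obeys
\begin{equation}\label{NS}
\partial_t\omega+u\cdot\nabla\omega-\omega\cdot\nabla u=\Delta\omega,\qquad \nabla\cdot\omega=0,\qquad u=K*\omega,
\end{equation}
where $K$ is the Biot-Savart kernel. Our data are divergence-free vector measures for which the scale-invariant norm
\[
\mn{\mu}=\sup_{y\in\R^3,\ \ell>0}\ell^{-1}|\mu|(B_\ell(y))
\]
is finite, $|\mu|$ being the total variation. The main example is a vortex filament, that is, the tangent measure of an oriented curve multiplied by a circulation $\alpha\in\R$. Write $y=(x,z)\in\R^2\times\R$. The straight filament $\omega_0=\alpha e_z\delta_{x=0}$ generates the \emph{Oseen vortex}
\begin{equation}\label{oseen}
\omega^g=\frac\alpha tG\Big(\frac x{\sqrt t}\Big)e_z,\qquad u^g=\frac\alpha{\sqrt t}\Big(v^G\Big(\frac x{\sqrt t}\Big),0\Big),
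\end{equation}
where $G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4}$ and $v^G(\xi)=\frac{\xi^\perp}{2\pi|\xi|^2}(1-e^{-|\xi|^2/4})$. Whether this datum generates any other three-dimensional solution is recorded as an open question in \cite{FS}.

In two dimensions the corresponding problem is solved. Gallay and Wayne \cite{GW} proved uniqueness for a Dirac mass, and Gallagher and Gallay \cite{GG} for every finite measure. In three dimensions, Giga and Miyakawa \cite{GM} proved well-posedness for small data in $M^{3/2}$. Circular filaments of any circulation were treated in \cite{FS,GS}, within the class of axisymmetric flows without swirl. Without symmetry, Bedrossian, Germain and Harrop-Griffiths \cite{BGH} constructed solutions for perturbed straight filaments and for smooth closed filaments of any circulation. These solutions are unique among those that are close to an Oseen profile as $t\searrow0$. Gancedo and Hidalgo-Torn\'e \cite{GH1} treated helical filaments, with a uniqueness class of the same kind. See also \cite{GH2,Vila} for helical flows of infinite energy and \cite{FIV} for the motion of viscous filaments.

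The work closest to ours is that of Bedrossian and Golding \cite{BG}, who replaced closeness to \eqref{oseen} by asymptotic two-dimensionality. Let $w(\tau,\xi,z)=e^\tau\omega(e^\tau,e^{\tau/2}\xi,z)$, and let $B_zL^2(m)$ be the Wiener algebra in $z$ with values in $L^2(\brak\xi^{2m}d\xi)$, $m>2$. They proved that a $z$-periodic mild solution with datum $\alpha e_z\delta_{x=0}$ equals $\omega^g$ if, in $B_zL^2(m)$ and as $\tau\to-\infty$,
\begin{center}
(i) $w$ is bounded,\qquad (ii) $w^\xi\to0$,\qquad (iii) $\partial_zw^z$ is bounded.
\end{center}
Without periodicity they impose these conditions on $w-\alpha Ge_z$, together with (iv) a bound on $z(w^z-\alpha G)$. Conditions (iii) and (iv) are not scale invariant. In particular, (iii) excludes any variation of $w^z$ of order one on the natural vertical scale $\sqrt t$, which is what a second self-similar solution would be expected to show.

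For general large critical data, some criterion is needed. Jia and \v Sver\'ak \cite{JS} proposed a mechanism for non-uniqueness, and examples that are smooth for $t>0$ are given in \cite{CP,CDP,HWY,HQSZ}. Those of \cite{HQSZ} have an axisymmetric datum and velocity in $L^\infty_tL^{3,\infty}$.

\section{Main results}

We give a scale-invariant uniqueness criterion that makes no reference to the initial datum. We then show that for the straight filament a continuous symmetry can replace it, and that for a large class of data the criterion is met by a solution.

\subsection{Preliminaries}

\begin{definition}
A \emph{regular solution} on $(0,T]$ with datum $\omega_0$ is a smooth solution of \eqref{NS} on $(0,T]\times\R^3$ such that $\sup_t\mn{\omega(t)}<\infty$, $u$ is bounded on $[t_0,T]\times\R^3$ for each $t_0>0$, and $\omega(t)\rightharpoonup^*\omega_0$ as $t\searrow0$.
\end{definition}

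This is the analogue of the class used in two dimensions \cite{GG}. No rate of growth is prescribed for $\|u(t)\|_\infty$ as $t\searrow0$. Solutions that are periodic in $z$ are included. We measure the failure of $\mu$ to be locally unidirectional by its \emph{tilt},
\[
b_\ell(\mu)=\sup_{y\in\R^3}\ \min_{|e|=1}\ \ell^{-1}|\mu\times e|(B_\ell(y)),\qquad \beta_R(\mu)=\sup_{0<\ell\le R}b_\ell(\mu),\quad 0<R\le\infty .
\]
The direction $e$ may depend on the ball. Both quantities are lower semicontinuous under weak-$*$ convergence of bounded sequences in $M^{3/2}$.

\subsection{Statement of Main Results}

\begin{theorem}\label{thm1}
For every $\Lambda>0$ there is $\eps_0(\Lambda)>0$ with the following property. Any datum $\omega_0$ has at most one regular solution on $(0,T]$ that satisfies $\sup_t\mn{\omega(t)}\le\Lambda$ and at least one of the conditions
\begin{itemize}
\item[(a)] $\limsup_{t\searrow0}\beta_{\sqrt t}(\omega(t))<\eps_0$;
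\item[(b)] $\liminf_{t\searrow0}\beta_R(\omega(t))<\eps_0$ for some $R>0$.
\end{itemize}
\end{theorem}

Condition (a) involves no scale above $\sqrt t$, and condition (b) involves only a sequence of times.

\begin{corollary}\label{cor1}
Let $\alpha\in\R$, and let $\omega$ be a regular solution with datum $\alpha e_z\delta_{x=0}$ and $\sup_t\mn{\omega(t)}\le\Lambda$. If (a) or (b) holds, then $\omega=\omega^g$. In particular, $\omega=\omega^g$ whenever the horizontal vorticity satisfies
\[
\liminf_{t\searrow0}\mn{\omega^x(t)}<\eps_0(\Lambda).
\]
\end{corollary}

\begin{remark}
The hypotheses of \cite[Theorems 2.1 and 2.2]{BG} imply those of Corollary \ref{cor1} on an initial time interval. Indeed, $\mn f\le2\|f\|_{L^\infty_zL^1_x}$, so (i) gives the Morrey bound and (ii) gives $\mn{\omega^x(t)}\to0$. By \cite[Lemma 3.2]{BG}, (i) also bounds $u$ in the subcritical space $L^\infty_zL^4_x$, locally uniformly for small $t>0$, and the usual bootstrap shows that the solution is regular. The equality $\omega=\omega^g$ then persists as long as $\omega$ is regular. Thus (iii), (iv) and periodicity can be deleted, and (i) and (ii) can be weakened.
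\end{remark}

Our second result has no smallness hypothesis.

\begin{theorem}\label{thm2}
Let $\alpha\ne0$, and let $\omega$ be a regular solution with datum $\alpha e_z\delta_{x=0}$. Suppose that $u$ is invariant under the rigid motions generated by $X=c_1(x^\perp,0)+c_2e_z$ for some $(c_1,c_2)\ne(0,0)$. Then $\omega=\omega^g$.
\end{theorem}

\begin{remark}
A second regular solution would therefore have to break every continuous Euclidean symmetry of the datum. The main case is $c_2=0$, that of axisymmetric flows with swirl, which remain three-dimensional under rescaling at the axis.
\end{remark}

The last result provides solutions in the class of Theorem \ref{thm1}.

\begin{theorem}\label{thm3}
For every $\Lambda>0$ there is $A>0$, and for every $\theta>0$ there is $\eps=\eps(\Lambda,\theta)>0$, such that the following holds. If $\nabla\cdot\omega_0=0$, $\mn{\omega_0}\le\Lambda$ and $\beta_R(\omega_0)\le\eps$, then $\omega_0$ has a regular solution for $0<t\le\eps R^2$ (for all $t>0$ if $R=\infty$) with
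\[
\mn{\omega(t)}\le A,\qquad \sqrt t\,\|u(t)\|_\infty\le A,\qquad \beta_{\sqrt t}(\omega(t))\le\theta .
\]
If moreover $\beta_\ell(\omega_0)\to0$ as $\ell\to0$, then this solution satisfies $\beta_{\sqrt t}(\omega(t))\to0$ as $t\searrow0$.
\end{theorem}

\begin{remark}
With $\theta<\eps_0(A)$, Theorems \ref{thm1} and \ref{thm3} give existence, and uniqueness in our class, in the following cases.
\begin{itemize}
\item Locally in time, for finitely many disjoint embedded closed $C^1$ filaments of arbitrary circulations, plus any divergence-free field in $L^{3/2}$. Here $\beta_\ell(\omega_0)\to0$, by uniform continuity of the tangent and H\"older's inequality. This gives the extension to curved filaments anticipated in \cite{BG}. The construction in \cite{BGH} is for a smooth curve and a background in $W^{1,12/11}$.
\item Globally in time, for $e_z\,\mu(dx)\,dz$, with $\mu$ any finite measure, plus a divergence-free perturbation that is small in $M^{3/2}$. For $\mu=\alpha\delta_0$, \cite{BGH} requires smallness in $B_zL^1_x$ and a further weighted condition.
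\item Globally in time, for a filament along a Lipschitz graph $x=\phi(z)$ whose slope is small in terms of $\alpha$. Corners are allowed.
\end{itemize}
\end{remark}

\begin{remark}
We do not prove unconditional uniqueness of the Oseen vortex in the absence of symmetry. The thresholds $\eps_0$ and $\eps$ come from compactness arguments and are not explicit.
\end{remark}

\subsection{Conventions}

\begin{itemize}
\item Balls are open, $r=|x|$, and $\brak y=(1+|y|^2)^{1/2}$. The superscripts $x$ and $\xi$ denote horizontal components.
\item We write $f\lesssim g$ for $f\le Cg$. Constants may depend on the fixed parameters $A$, $\Lambda$, $\alpha$ and on the order of a derivative.
\item A solution is referred to by either $\omega$ or $u$, and $u_0=K*\omega_0$. Subsequences are not relabeled.
\end{itemize}

\section{Preliminaries}

\subsection{Analysis in Morrey Spaces}

Set
\[
I\mu(y)=\int\frac{d|\mu|(y')}{|y-y'|^2},\qquad [f]_\ell=\sup_y\frac1{|B_\ell|}\int_{B_\ell(y)}|f| ,
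\]
so that $|K*\mu|\lesssim I\mu$. The next lemma is the weak endpoint of an inequality of Adams \cite{Adams}.

\begin{lemma}\label{lem:pot}
If $\mn\mu\le\Lambda$, then $|\{I\mu>\lambda\}\cap B_\ell|\le C\Lambda^2\ell\lambda^{-2}$ for every ball $B_\ell$ and every $\lambda>0$. Consequently $[(I\mu)^p]_\ell\le C_p(\Lambda/\ell)^p$ for $1\le p<2$.
\end{lemma}

\begin{proof}
The part of $\mu$ outside $B_{2\ell}$ contributes at most $C_0\Lambda/\ell$ to $I\mu$ on $B_\ell$. The claim is trivial for $\lambda\le2C_0\Lambda/\ell$, so it suffices to treat $\mu'=\mu|_{B_{2\ell}}$. Let $\mathcal M$ be the maximal operator. Splitting the integral at distance $d$ gives $I\mu'\le C(d\,\mathcal M\mu'+\Lambda/d)$, hence $(I\mu')^2\le C\Lambda\mathcal M\mu'$. The weak $(1,1)$ inequality and $|\mu'|(\R^3)\le2\Lambda\ell$ give the first bound. The second follows by integrating in $\lambda$.
\end{proof}

Let $O_t$ be the kernel of $e^{t\Delta}\mathbb P\nabla\cdot$, where $\mathbb P$ is the Leray projector. The classical bound $|O_t(y)|\lesssim(|y|+\sqrt t)^{-4}$ gives $[O_t*F]_\ell\lesssim t^{-1/2}[F]_{\ell+\sqrt t}$. Hence, with both bounds understood for all times and all $\ell$,
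\begin{equation}\label{duh}
[F(t)]_\ell\le t^{-1/4}(\ell+\sqrt t)^{-3/2}\quad\Longrightarrow\quad\Big[\int_0^tO_{t-s}*F(s)\,ds\Big]_\ell\lesssim t^{1/4}(\ell+\sqrt t)^{-3/2}.
\end{equation}
A regular solution satisfies, for $0<t_0<t$,
\begin{equation}\label{mild}
u(t)=e^{(t-t_0)\Delta}u(t_0)-\int_{t_0}^tO_{t-s}*(u\otimes u)(s)\,ds .
\end{equation}
Indeed, the two sides are bounded and have the same curl and divergence, and $[\,\cdot\,]_\ell$ of each tends to zero as $\ell\to\infty$.

We use the standard theory of bounded solutions of \eqref{mild}. They are determined by their initial values, and bounded data have a solution for a time $c\|u(t_0)\|_\infty^{-2}$ \cite{GIM}. If $|u|\le L$ on a time interval of length $d$, then every derivative of $u$ at the final time is bounded in terms of $L$ and $d$ \cite[Section 4]{KNSS}. Finally, $u(t)$ is real analytic in space for $t>t_0$ \cite{Gub}.

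Let $\cS(A)$ be the set of regular solutions on $(0,1]$ that satisfy $\mn{\omega(t)}\le A$ and the \emph{Type I bound} $\sqrt t\|u(t)\|_\infty\le A$. Its elements obey $|\partial_t^j\nabla^ku|\lesssim t^{-j-(k+1)/2}$, with constants depending only on the Type I bound. The \emph{rescaling at} $(t_*,y_*)$ is the map
\[
u\mapsto\sqrt{t_*}\,u(t_*t,y_*+\sqrt{t_*}\,y).
\]
For $t_*\le1$ it preserves $\cS(A)$ and any uniform bound on $b_{\sqrt t}(\omega(t))$.

\begin{lemma}\label{lem:cpt}
Every $u\in\cS(A)$ satisfies \eqref{mild} with $t_0=0$, and
\begin{equation}\label{basic}
[\,|u(t)|^2]_\ell\lesssim t^{-1/4}(\ell+\sqrt t)^{-3/2},\qquad[u(t)-e^{t\Delta}u_0]_\ell\lesssim t^{1/4}(\ell+\sqrt t)^{-3/2}.
\end{equation}
Every sequence in $\cS(A)$ has a subsequence converging in $C^\infty_{loc}((0,1]\times\R^3)$ to an element of $\cS(A)$, whose datum is the weak-$*$ limit of the data.
\end{lemma}

\begin{proof}
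The first bound follows from the Type I bound and Lemma \ref{lem:pot} with $p=3/2$. Since $\int_{|y|>L}|y|^{-2}d|\mu|\lesssim\mn\mu/L$, bounded weak-$*$ convergent sequences in $M^{3/2}$ may be tested against continuous functions of size $O(\brak y^{-2})$, such as $e^{t\Delta}K$. We may therefore let $t_0\to0$ in \eqref{mild}, and \eqref{duh} gives the second bound. Compactness follows from the derivative estimates. The Biot-Savart law and \eqref{basic} pass to the limit by the same tail bound, and \eqref{basic} identifies the datum of the limit.
\end{proof}

\subsection{The Vorticity Equation on $\R^2$}

\begin{theorem}[{From \cite[Theorem 1.1 and Sections 2.1, 3]{GG}}]\label{thm:2d}
For a finite measure $\mu$ on $\R^2$, the 2d vorticity equation has at most one solution $\Omega\in C((0,T);L^1\cap L^\infty)$ that is bounded in $L^1$ and satisfies $\Omega(t)\rightharpoonup^*\mu$ as $t\searrow0$. It obeys
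\[
|\Omega(t,x)|\le\frac Ct\int e^{-|x-x'|^2/8t}\,d|\mu|(x'),
\]
where $C$ depends only on an upper bound for $|\mu|(\R^2)$.
\end{theorem}

Call a regular solution \emph{planar} if $\omega\times e\equiv0$ for a fixed unit vector $e$. In coordinates with $e=e_z$, the divergence condition gives $\omega=\Omega(t,x)e_z$ and $\omega_0=e_z\,\mu(dx)\,dz$. Using large balls, we get $2\|\Omega(t)\|_{L^1}\le\mn{\omega(t)}$ and $2|\mu|(\R^2)\le\mn{\omega_0}$. Continuity of $\Omega$ in $L^1\cap L^\infty$ follows from Duhamel's formula, so Theorem \ref{thm:2d} applies. It gives $|u|\lesssim\int(|x-x'|+\sqrt t)^{-1}d|\mu|(x')$, while $I\omega_0=\pi\int|x-x'|^{-1}d|\mu|(x')$. Thus planar solutions with $\mn{\omega_0}\le\Lambda$ satisfy
\begin{equation}\label{planar}
|u(t,y)|\le C_1\min\{t^{-1/2},I\omega_0(y)\},\qquad C_1=C_1(\Lambda).
\end{equation}
We also note that $\omega(t)\times e=0$ if and only if $u(t)$ is invariant under translations along $e$ and under reflection across $e^\perp$.

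\begin{lemma}\label{lem:flat}
If $u\in\cS(A)$ and $b_{\sqrt t}(\omega(t))=0$ for all $t$, then $u$ is planar.
\end{lemma}

\begin{proof}
Let $t_k\to0$. For some unit vector $e_k$, the field $\omega(t_k)\times e_k$ vanishes on a ball, and hence everywhere by analyticity. Forward uniqueness propagates the two symmetries just mentioned, so $\omega(t)\times e_k=0$ for $t\ge t_k$. Take for $e$ a limit point of $(e_k)$.
\end{proof}

\subsection{The Linearized Equation}

For a vector field $v$ on $(0,1]\times\R^3$ define the scale-invariant quantities
\[
D(v)=\sup_t\sqrt t\,\|v(t)\|_\infty,\qquad N(v)=\sup_{t,\ell}\,t^{-1/4}(\ell+\sqrt t)^{3/2}[v(t)]_\ell\ \ge D(v).
\]
Given $u_1,u_2\in\cS(A)$, we call $v$ a \emph{null solution} for $(u_1,u_2)$ if $N(v)<\infty$ and
\begin{equation}\label{null}
v(t)=-\int_0^tO_{t-s}*(u_1\otimes v+v\otimes u_2)(s)\,ds .
\end{equation}
By Lemma \ref{lem:cpt}, $u_1-u_2$ is a null solution when $u_1$ and $u_2$ have the same datum. By Gr\"onwall's inequality, a null solution that vanishes for small times vanishes identically.

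\begin{lemma}\label{lem:null}
Null solutions satisfy $N(v)\lesssim D(v)$ and $|\partial_t^j\nabla^kv|\lesssim D(v)t^{-j-(k+1)/2}$. If $v_n$ are null solutions with $D(v_n)\le1$ for pairs converging in $\cS(A)$, then a subsequence converges in $C^\infty_{loc}((0,1]\times\R^3)$ to a null solution for the limit pair.
\end{lemma}

\begin{proof}
We have $[\,|v(t)|^2]_\ell\le DN\,t^{-1/4}(\ell+\sqrt t)^{-3/2}$. By \eqref{basic} and the Cauchy-Schwarz inequality,
\[
[\,|u_i(t)||v(t)|\,]_\ell\lesssim(DN)^{1/2}t^{-1/4}(\ell+\sqrt t)^{-3/2}.
\]
Then \eqref{duh} gives $N\lesssim(DN)^{1/2}$, that is, $N\lesssim D$. The derivative bounds follow from parabolic smoothing for \eqref{null} on $[t/2,t]$. The displayed estimate also shows that times $s$ near zero contribute uniformly little to \eqref{null}, so this equation passes to the limit by dominated convergence.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

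\subsection{Proof Sketch}

In \cite{BG} the variable $z$ is not rescaled, and conditions (iii) and (iv) supply compactness in $z$. We rescale all variables about arbitrary points, so that compactness comes from parabolic smoothing alone. This compactness is only local. To make it sufficient, we apply it to the normalized difference of two solutions, at a point where that difference is nearly maximal. There are four steps.
\begin{itemize}
\item First, we show that the Oseen vortex has no nonzero null solution.
\item Second, two successive blow-ups give uniqueness for Type I solutions of small tilt.
\item Third, we show that small tilt implies the Type I bound, and that it propagates forward in time.
\item Fourth, we combine these facts.
\end{itemize}

\subsection{Step 1: Linear Rigidity}

The next proof uses three known observations. Each fixed vertical frequency becomes two-dimensional as $t\searrow0$ \cite{BGH}. The 2d linearized transport operator is skew-symmetric for the Gaussian weight \cite{GW}. The radial component of the vorticity is not stretched by $u^g$ \cite{GMae}.

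\begin{proposition}\label{prop:lin}
For every $\alpha\in\R$, the only null solution for $(u^g,u^g)$ is zero.
\end{proposition}

\begin{proof}
Let $v$ be a null solution with $D(v)\le1$. Then $\eta=\nabla\times v$ satisfies $|\eta|\lesssim1/t$ and
\begin{equation}\label{eta}
\partial_t\eta-\Delta\eta+u^g\cdot\nabla\eta-\eta\cdot\nabla u^g=F:=\omega^g\cdot\nabla v-v\cdot\nabla\omega^g,\qquad|F|\lesssim t^{-2}e^{-r^2/5t}.
\end{equation}

\emph{Localization.} For $t\le0$, extend $v$ and $F$ by zero and $u^g$ by its initial value. Away from the axis, $u^g$ and $F$ are then smooth. There \eqref{eta} holds in distributions across $t=0$, because $v(t)\to0$ in $L^1_{loc}$. Take a point with $r\ge\sqrt t$ and rescale so that $r=1$. On $(t-2,t]\times B_{1/2}(y)$, all derivatives of $u^g$ and $F$ are uniformly bounded, and so is the $L^1$ norm of $v$. Interior estimates for parabolic systems with smooth coefficients bound $\partial_t\eta$ on $[t-1,t]\times\{y\}$. Since $\eta$ vanishes for negative times, undoing the scaling gives
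\begin{equation}\label{poly}
|\eta|\lesssim t\,r^{-4}\qquad\text{for }r\ge\sqrt t .
\end{equation}

Choose $c$ with $|\nabla u^g|\le c/r^2$, and set $\mathcal P=\partial_t+u^g\cdot\nabla-\Delta-c/r^2$. By Kato's inequality, $\mathcal P|\eta|\le|F|$. The functions $\psi_1=t^{-1}e^{-r^2/5t}$ and $\psi_2=t^{1/4}r^{-3}$ satisfy
\[
\mathcal P\psi_1=\Big(\frac{r^2}{25t^2}-\frac1{5t}-\frac c{r^2}\Big)\psi_1\ge\frac{\psi_1}t,\qquad\mathcal P\psi_2=\Big(\frac1{4t}-\frac{9+c}{r^2}\Big)\psi_2\ge0
\]
on $\{r\ge L\sqrt t\}$, if $L$ is large. Fix $C$ such that $|F|\le C\psi_1/t$ everywhere and $|\eta|\le C\psi_1$ for $r\le L\sqrt t$. For any $\theta>0$, \eqref{poly} gives $|\eta|\le\theta\psi_2$ on $\{r\ge L\sqrt t\}$ for all $t$ up to some $t_\theta>0$. For $t\ge t_\theta$ all the functions and coefficients are bounded on this region, and the comparison principle gives $|\eta|\le C\psi_1+\theta\psi_2$. We let $\theta\to0$ and interpolate with Lemma \ref{lem:null} to obtain
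\begin{equation}\label{gauss}
|\nabla^k\eta|\lesssim t^{-1-k/2}e^{-r^2/6t}.
\end{equation}

It follows that $v=K*\eta$, since the difference is bounded and harmonic and its averages over large balls tend to zero. The circulation $\int\eta^z\,dx$ is independent of $z$, because $\nabla\cdot\eta=0$. For $\chi\in C_c^\infty(\R^3)$,
\[
\Big|\ell^{-1}\int\eta^z\chi(y/\ell)\,dy\Big|\lesssim\ell\,[v]_\ell\to0\qquad\text{as }\ell\to\infty,
\]
so this circulation is zero.

\emph{Reduction to two dimensions.} Convolve $v$ in $z$ with a Schwartz function whose Fourier transform has compact support. This preserves \eqref{eta} and the conclusions above, and it suffices to show that every such convolution vanishes. We keep the same notation and allow constants to depend on the kernel. By Bernstein's inequality, $\partial_z$ now acts boundedly in $L^\infty_z$ with values in any Banach space.

Put $\tau=\log t$, $\lambda=\sqrt t\le1$, $\xi=x/\lambda$, and
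\[
\eta=t^{-1}w(\tau,\xi,z),\qquad v=t^{-1/2}V(\tau,\xi,z),\qquad q=\xi\cdot w^\xi .
\]
Let $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\R^2,G^{-1}d\xi)$, which embeds in $L^1\cap L^2$. By \eqref{gauss}, the function $n(\tau)=\sup_z(\|w\|+\|q\|)$ is bounded on $(-\infty,0]$. We have
\[
V(\xi,z)=\int_\R\int_{\R^2}K(\xi-\xi',\zeta)\,w(\xi',z-\lambda\zeta)\,d\xi'd\zeta .
\]
Let $V_0$ be the same integral with $\lambda=0$. Then $V_0^\xi$ is the 2d Biot-Savart velocity of $w^z$, and $\|V_0\|_{L^4_\xi}\lesssim n$ by the Hardy-Littlewood-Sobolev inequality. The $L^2_\xi$ and $L^\infty_\xi$ norms of $K(\cdot,\zeta)$ are $O(|\zeta|^{-1})$ and $O(|\zeta|^{-2})$ respectively. Also, $\|w(\cdot,z-\lambda\zeta)-w(\cdot,z)\|\lesssim\min(1,\lambda|\zeta|)\,n$. Therefore
\[
\|V-V_0\|_\infty\lesssim n\int_\R|\lambda\zeta|^{1/2}\min(|\zeta|^{-1},|\zeta|^{-2})\,d\zeta\lesssim\lambda^{1/2}n .
\]
With $\cL=\Delta_\xi+\frac12\xi\cdot\nabla_\xi+1$, equation \eqref{eta} and the identity $\nabla_\xi\cdot w^\xi=-\lambda\partial_zw^z$ give
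\begin{align*}
(\partial_\tau-\cL+\alpha v^G\cdot\nabla_\xi)w^z&=-\alpha V_0^\xi\cdot\nabla_\xi G+f^z,\\
(\partial_\tau-\cL+\alpha v^G\cdot\nabla_\xi)w^\xi&=\alpha w^\xi\cdot\nabla_\xi v^G+f^\xi,\\
(\partial_\tau-\cL+\alpha v^G\cdot\nabla_\xi)q&=-\tfrac12q+2\lambda\partial_zw^z+\xi\cdot f^\xi,
\end{align*}
where $f=\lambda^2\partial_z^2w+\alpha\lambda G\partial_zV-\alpha\big((V-V_0)^\xi\cdot\nabla_\xi G\big)e_z$. The bounds above give $\|f\|+\|\xi\cdot f^\xi\|\lesssim\lambda^{1/2}n$.

\emph{Energy estimates.} The operator $v^G\cdot\nabla_\xi$ is skew-symmetric. Next,
\[
(V_0^\xi\cdot\nabla_\xi G,w^z)=-\tfrac12\int(\xi\cdot V_0^\xi)\,w^z\,d\xi=0,
\]
because $\xi\cdot(\xi-\xi')^\perp$ is antisymmetric in $(\xi,\xi')$. Writing $v^G=\phi(|\xi|)\xi^\perp$, we find $|(w^\xi\cdot\nabla_\xi v^G)\cdot w^\xi|\le|\phi'||q||w^\xi|$, and $\phi'$ is bounded. The Gaussian Poincar\'e inequality reads $2(\cL h,h)\le-\|h\|^2+|\int h\,d\xi|^2\le0$. In our case $\int w^zd\xi=0$ and $\int w^\xi d\xi=\lambda\int\xi\,\partial_zw^zd\xi=O(\lambda n)$. Hence, for each $z$,
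\begin{align*}
\partial_\tau\|w^z\|^2&\le-\|w^z\|^2+C\lambda^{1/2}n^2,\qquad\partial_\tau\|q\|^2\le-\|q\|^2+C\lambda^{1/2}n^2,\\
\partial_\tau\|w^\xi\|^2&\le-\|w^\xi\|^2+C\|q\|\|w^\xi\|+C\lambda^{1/2}n^2.
\end{align*}
For $C'$ large, $Y=\|w\|^2+C'\|q\|^2$ thus satisfies $\partial_\tau Y\le-\frac12Y+Ce^{\tau/4}n^2$. Since $Y$ is bounded, we may integrate from $-\infty$ and take the supremum in $z$. This gives
\[
n(\tau)^2\lesssim\int_{-\infty}^\tau e^{\tau'/4}n(\tau')^2\,d\tau',
\]
and $n\equiv0$ by Gr\"onwall's inequality.
\end{proof}

\subsection{Step 2: Uniqueness of Type I Solutions}

\begin{lemma}\label{lem:linplanar}
If $u_1,u_2\in\cS(A)$ are planar and have the same datum, then the only null solution for $(u_1,u_2)$ is zero.
\end{lemma}

\begin{proof}
Suppose $v\ne0$. Then $D_n=\sup_{t\le1/n}\sqrt t\|v(t)\|_\infty$ is positive for every $n$. Choose $t_n\le1/n$ and $y_n$ with $\sqrt{t_n}|v(t_n,y_n)|\ge D_n/2$, and rescale $u_1$, $u_2$ and $v/D_n$ at $(t_n,y_n)$. By Lemmas \ref{lem:cpt} and \ref{lem:null}, we obtain in the limit a planar pair $(U_1,U_2)$ with a common datum, and a null solution for this pair that does not vanish at $(1,0)$.

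Choose coordinates in which the original datum is $e_z\,\mu(dx)\,dz$. The rescaled data correspond to the measures $E\mapsto\mu(x_n+\sqrt{t_n}E)$. We may assume $x_n\to x_\infty\in\R^2\cup\{\infty\}$. Since $\mu$ is finite, $|\mu|(B_{L\sqrt{t_n}}(x_n)\setminus\{x_\infty\})\to0$ for each $L$. The limit measure is therefore a multiple, possibly zero, of one Dirac mass. By Theorem \ref{thm:2d}, $U_1=U_2$ is a translate of an Oseen vortex. This contradicts Proposition \ref{prop:lin}.
\end{proof}

\begin{proposition}\label{prop:gap}
For every $A$ there is $\delta(A)>0$ such that two elements of $\cS(A)$ with the same datum coincide, provided both satisfy $b_{\sqrt t}(\omega(t))\le\delta(A)$ on $(0,1]$.
\end{proposition}

\begin{proof}
Otherwise there are pairs with a common datum, with tilt at most $1/n$, and with differences $v_n\ne0$. Rescale each pair, together with $v_n/D(v_n)$, at a point where $\sqrt t|v_n|\ge D(v_n)/2$. In the limit we obtain a nonzero null solution for a pair with a common datum and zero tilt. This contradicts Lemmas \ref{lem:flat} and \ref{lem:linplanar}.
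\end{proof}

\subsection{Step 3: A Priori Bounds}

That alignment of the vorticity prevents singularities goes back to Constantin and Fefferman \cite{CF}. The next two lemmas adapt the blow-up approach to this fact, due to Giga and Miura \cite{GMiu}; see also \cite{KNSS}.

\begin{lemma}\label{lem:pick}
Let $u_n$ be regular solutions on $(0,T_n]$ with $\mn{\omega_n(t)}\le\Lambda$ and $\sqrt{T_n}\|u_n(T_n)\|_\infty\to\infty$. There are $t_n\in[T_n/2,T_n]$, $y_n\in\R^3$ and $\lambda_n=o(\sqrt{T_n})$ such that a subsequence of
\[
\lambda_nu_n(t_n+\lambda_n^2t,\,y_n+\lambda_ny)
\]
converges locally smoothly to a bounded solution of \eqref{NS} on $(-\infty,0]\times\R^3$, with $\mn{\omega(t)}\le\Lambda$ and $u(0,0)\ne0$.
\end{lemma}

\begin{proof}
Let $t_n$ maximize $(t-T_n/2)^{1/2}\|u_n(t)\|_\infty$ on $[T_n/2,T_n]$. Set $\lambda_n=\|u_n(t_n)\|_\infty^{-1}$ and $d_n=t_n-T_n/2$, so that $d_n/\lambda_n^2\to\infty$. On $[t_n-d_n/2,t_n]$ we have $\lambda_n|u_n|\le\sqrt2$. Choose $y_n$ with $\lambda_n|u_n(t_n,y_n)|\ge1/2$, and pass to the limit as in Lemma \ref{lem:cpt}.
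\end{proof}

\begin{lemma}\label{lem:typeI}
For every $\Lambda$ there are $\eps_1,A_1>0$ such that a regular solution with $\mn{\omega(t)}\le\Lambda$ and $\beta_{\sqrt t}(\omega(t))\le\eps_1$ on $(0,T]$ satisfies $\sqrt t\|u(t)\|_\infty\le A_1$ on $(0,T]$.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lem:pick} applies to a sequence with $\beta_{\sqrt t}(\omega_n(t))\le1/n$. Since $\lambda_n=o(\sqrt{T_n})$, the limit has $\beta_\infty(\omega(t))=0$. By Lemma \ref{lem:flat} it is planar on $(-S,0]$ for every $S$. Then \eqref{planar} gives $|u(0,0)|\le C_1S^{-1/2}$ for every $S$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:prop}
For every $\Lambda$ there is $A_2$, and for every $\delta>0$ there is $\eps_2=\eps_2(\Lambda,\delta)>0$, with the following property. Let $u$ be a regular solution on $(0,T]$ that is bounded up to $t=0$ together with its derivatives. If $\mn{\omega_0}\le\Lambda$ and $\beta_R(\omega_0)\le\eps_2$, then for $0<t\le\min(T,\eps_2R^2)$,
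\[
\mn{\omega(t)}\le A_2,\qquad\sqrt t\,\|u(t)\|_\infty\le A_2,\qquad b_{\sqrt t}(\omega(t))\le\delta .
\]
\end{proposition}

\begin{proof}
Take $C_1$ from \eqref{planar}, and let $\kappa>0$ be an absolute constant to be fixed below. The function
\[
\Phi(t)=\max\Big\{\frac{\sqrt t\,\|u(t)\|_\infty}{2C_1},\ \frac{\sqrt t}\kappa\sup_y\big(|u(t,y)|-C_1I\omega_0(y)\big)_+,\ \frac{b_{\sqrt t}(\omega(t))}\delta\Big\}
\]
is continuous and tends to zero as $t\searrow0$.

\emph{The Morrey bound.} Suppose that $\Phi\le1$ on $(0,t_*]$. The first entry of $\Phi$ and parabolic smoothing give $|u||\omega|\le C(\Lambda)s^{-3/2}$ at each time $s\le t_*$. Let $E_s=\{C_1I\omega_0>\kappa s^{-1/2}\}$. By Lemma \ref{lem:pot}, $|E_s\cap B_\ell|\le C(\Lambda)\kappa^{-2}\ell s$. Outside $E_s$, the second entry of $\Phi$ gives $|u(s)|\le2\kappa s^{-1/2}$. Hence
\[
\mn{\,|u(s)||\omega(s)|\,}\le s^{-1/2}\big(2\kappa\mn{\omega(s)}+C(\Lambda)\kappa^{-2}\big).
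\]
Duhamel's formula for $\omega$ now gives, with an absolute constant $C_0$,
\[
\mn{\omega(t)}\le\Lambda+C_0\int_0^t\frac{2\kappa\mn{\omega(s)}+C(\Lambda)\kappa^{-2}}{\sqrt{s(t-s)}}\,ds .
\]
Fix $\kappa=(4\pi C_0)^{-1}$. Absorbing the first term of the integrand, we get $\mn{\omega(t)}\le A_2$ on $(0,t_*]$. Here $A_2$ depends only on $\Lambda$, and we may take $A_2\ge2C_1$.

\emph{Closing the bootstrap.} We may assume $\delta\le\delta(A_2)$. If no $\eps_2$ works, there are solutions $u_n$ with $\beta_{R_n}(\omega_{0,n})\le1/n$ for which $\Phi$ first reaches $1$ at a time $t_n\le R_n^2/n$. Each entry of $\Phi$ is a supremum over $y$. Choose $y_n$ at which one of the three expressions exceeds $3/4$, and rescale at $(t_n,y_n)$. The rescaled solutions lie in $\cS(A_2)$. A subsequence converges to some $u\in\cS(A_2)$ with
\[
b_{\sqrt t}(\omega(t))\le\delta,\qquad\mn{\omega_0}\le\Lambda,\qquad\beta_\infty(\omega_0)=0 .
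\]
Taking a limit of the optimal directions for the balls $B_\ell(0)$ as $\ell\to\infty$, we find $e$ with $\omega_0\times e=0$. The translates of $u$ along $e$, and its reflection across $e^\perp$, thus have the same datum as $u$ and obey the same bounds. By Proposition \ref{prop:gap} they equal $u$, so $u$ is planar.

By \eqref{planar} and lower semicontinuity, $|u(1,0)|\le C_1$ and $|u(1,0)|\le C_1\liminf_nI\omega_{0,n}(0)$, where $\omega_{0,n}$ now denotes the rescaled datum. Moreover $\omega(1)\times e=0$. Each of the three expressions at $(1,0)$ therefore has upper limit at most $1/2$. This contradicts the choice of $y_n$.
\end{proof}

\subsection{Step 4: Conclusion}

\begin{proof}[Proof of Theorem \ref{thm1}]
Set $A=\max(\Lambda,A_1,A_2)$, $\delta=\delta(A)$ and $\eps_0=\min(\delta,\eps_1,\eps_2(\Lambda,\delta))$. We claim that a solution satisfying (a) or (b) obeys
\[
\sqrt t\,\|u(t)\|_\infty\le A,\qquad b_{\sqrt t}(\omega(t))\le\delta
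\]
for all small $t$. Under (a), this follows from Lemma \ref{lem:typeI}. Under (b), take $t_k\to0$ with $\beta_R(\omega(t_k))<\eps_0$, and apply Proposition \ref{prop:prop} from time $t_k$. For $t_k<t\le\min(T,\eps_2R^2)$ it gives $\sqrt{t-t_k}\,\|u(t)\|_\infty\le A$ and $b_{\sqrt{t-t_k}}(\omega(t))\le\delta$. The claim follows on letting $k\to\infty$.

After a rescaling, Proposition \ref{prop:gap} shows that two such solutions agree for small times. By forward uniqueness they agree on $(0,T]$.
\end{proof}

\subsection{Proof of Corollary}

\begin{proof}[Proof of Corollary \ref{cor1}]
The solution $\omega^g=e^{t\Delta}\omega_0$ is regular and has zero tilt, and $\mn{\omega^g(t)}\le\mn{\omega_0}\le\Lambda$. So Theorem \ref{thm1} gives $\omega=\omega^g$. The last assertion follows from $\beta_R(\omega)\le\mn{\omega^x}$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\subsection{Proof Sketch}

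There are again four steps.
\begin{itemize}
\item First, we derive the Type I bound from the symmetry. If $c_2\ne0$, all blow-up limits are planar and Proposition \ref{prop:gap} finishes the proof.
\item Second, in the axisymmetric case, we show that the circulation around horizontal circles stays between $0$ and $\alpha$.
\item Third, we construct a relative energy that is dissipated whatever the size of the perturbation.
\item Fourth, we use the Morrey bound to show that this energy vanishes initially.
\end{itemize}
The functional in the third step is of energy-Casimir type. Such functionals are known for steady swirling flows \cite{SH,CS}, and have been applied to viscous Couette flow \cite{YWR}. A related use of Arnold's variational principle for the planar Oseen vortex appears in \cite{GS2}. What has to be proved here is that viscosity and the spreading of the vortex together have a favorable sign. This is Lemma \ref{lem:calib}.

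\subsection{Step 1: The Type I Bound and the Helical Case}

For an axisymmetric field, let $\bar u=u^re_r+u^ze_z$. Let $Q_R=(-R^2,0]\times B_R(0)$.

\begin{theorem}[{From \cite[Section 2 and Theorem 1.2]{LZ}}]\label{thm:LZ}
Let $u$ be a bounded axisymmetric solution of the Navier-Stokes equations on $(-\infty,0]\times\R^3$. Suppose that $u$ and $\bar u$ are curls of fields in $L^\infty_tBMO$. Then
\[
\sup_{Q_{R/2}}|ru^\theta|^2\le CR^{-5}\int_{Q_R}|ru^\theta|^2,
\]
with $C$ independent of $R$. If $ru^\theta$ is bounded, then $u=0$.
\end{theorem}

The symmetry hypothesis says that $X\cdot\nabla u=u\cdot\nabla X$. After a rescaling about $y_n$ with length scale $\lambda_n\to0$, the field $X$ is replaced by $\lambda_n^{-1}X(y_n)+c_1(x^\perp,0)$. If $|X(y_n)|/\lambda_n$ is unbounded, any locally smooth limit is therefore invariant under translations in some direction $e$. This is always the case when $c_2\ne0$. Otherwise the limit is axisymmetric about a vertical line.

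\begin{lemma}
Under the hypotheses of Theorem \ref{thm2}, $\sup_t\sqrt t\|u(t)\|_\infty<\infty$.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lem:pick} applies with $T_n\to0$. Denote the nonzero limit again by $u$. Suppose first that it is invariant along $e$. Then $u-(u\cdot e)e$ is a planar solution with vorticity $(\omega\cdot e)e$, and it vanishes by \eqref{planar}, applied from arbitrarily early times. So $u\cdot e$ is a bounded ancient solution of the heat equation, hence a constant. Then $\omega=0$ and $u=K*\omega=0$, a contradiction.

Suppose next that $u$ is axisymmetric. After a translation, the axis is $\{x=0\}$. The fields $u=K*\omega$ and $\bar u=K*(\omega^\theta e_\theta)$ have stream functions whose gradients are bounded by $CI\omega$. These lie in $L^\infty_tBMO$ by Lemma \ref{lem:pot} and Poincar\'e's inequality. Let $S(R)=\sup_{Q_R}|ru^\theta|$. Since $R[u]_R\lesssim1$, Theorem \ref{thm:LZ} gives $S(R)^2\le CS(2R)$ with $C\ge1$. Iterating, we get $S(R)\le CS(2^kR)^{2^{-k}}$. As $S(2^kR)\lesssim2^kR$, it follows that $S(R)\le C$ for all $R$. Theorem \ref{thm:LZ} then gives $u=0$, again a contradiction.
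\end{proof}

After a rescaling we may thus assume $u,u^g\in\cS(A)$.

\begin{proof}[Proof of Theorem \ref{thm2} for $c_2\ne0$]
Let $U$ be a limit of rescalings at points $(t_n,y_n)$ with $t_n\to0$. It is invariant along some $e$. Its datum is either zero or a vertical filament, and in the latter case $e=\pm e_z$. In both cases $e\cdot U_0=0$, so $[e\cdot U(t)]_1\to0$ by \eqref{basic}. Since $(\partial_t+U\cdot\nabla-\Delta)(e\cdot U)=0$, the quantity $J(t)=\int|e\cdot U|\exp(-\brak y)\,dy$ satisfies $J'\lesssim t^{-1/2}J$ and $J(0+)=0$. Thus $e\cdot U=0$, and $U$ is planar. As the points $(t_n,y_n)$ were arbitrary, $b_{\sqrt t}(\omega(t))\to0$. Proposition \ref{prop:gap} and forward uniqueness give $u=u^g$.
\end{proof}

\subsection{Step 2: Bounds on the Circulation}

From now on $u$ is axisymmetric. Let $v=u-u^g$, which is a null solution, and set
\[
a=\frac\alpha{2\pi},\qquad\Gamma=\frac{ru^\theta}a,\qquad s=\frac{r^2}{4t},\qquad g(s)=1-e^{-s}.
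\]
Then $v=\bar u+ar^{-1}(\Gamma-g)e_\theta$. The function $\Gamma$ is smooth in $(t,s,z)$ and satisfies $|\Gamma|\lesssim s$, since $|\omega|\lesssim1/t$. Regarding $\partial_t$ as taken at fixed $y$, we have
\begin{align}
(\partial_t+\bar u\cdot\nabla)\Gamma&=\Big(\Delta-\frac2r\partial_r\Big)\Gamma=\Gamma_{zz}+\frac st\Gamma_{ss},\label{Gam}\\
(\partial_t+\bar u\cdot\nabla)\bar u+\nabla\Pi&=\Delta\bar u+a^2r^{-3}(\Gamma^2-g^2)e_r,\label{mer}
\end{align}
where $\Pi=(-\Delta)^{-1}\nabla\cdot\nabla\cdot(u\otimes v+v\otimes u^g)$.

\begin{lemma}\label{lem:Gam}
We have $0\le\Gamma<1$ and $1-\Gamma\lesssim e^{-r/\sqrt t}$. For $k\ge1$, $|\nabla^k\Gamma|\lesssim t^{-k/2}e^{-r/(2\sqrt t)}$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be a locally Lipschitz subsolution of \eqref{Gam} that vanishes on the axis and grows at most linearly. Integration by parts gives
\[
\frac d{dt}\int fe^{-\brak y}\,dy\le\int f\Big(\Delta+\bar u\cdot\nabla+\frac2r\partial_r\Big)e^{-\brak y}\,dy\lesssim t^{-1/2}\int fe^{-\brak y}\,dy .
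\]
So $f=0$ if this integral tends to zero as $t\searrow0$. Since $N(v)<\infty$, we have $\int|\Gamma-1|e^{-\brak y}dy\to0$. The choices $f=(\Gamma-1)_+$ and $f=(-\Gamma)_+$ therefore give $0\le\Gamma\le1$. The strong maximum principle in $\{r>0\}$ gives $\Gamma<1$, because $\Gamma$ vanishes on the axis.

For $L=2A+4$, the function $\psi=e^{L-r/\sqrt t}$ is a supersolution on $\{r\ge L\sqrt t\}$, and $\psi\ge1$ elsewhere. The choice $f=(1-\Gamma-\psi)_+$ gives $1-\Gamma\le\psi$. The derivative bounds follow by interpolation.
\end{proof}

\subsection{Step 3: The Lyapunov Functional}

For $0\le\gamma<1$ and $s>0$ define
\begin{gather*}
\sigma=-\log(1-\gamma),\qquad p=\sigma(1-\gamma),\qquad k=(1-\gamma)(\gamma-p),\qquad m(\gamma,s)=\gamma-\frac{s\gamma}\sigma,\\
h(\gamma,s)=\frac1s\int_{g(s)}^\gamma m\,d\gamma',\qquad Z(\gamma,s)=\int_{g(s)}^\gamma\Big(\frac{2p}sm_\gamma+m_s\Big)d\gamma' .
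\end{gather*}
Subscripts on these functions denote partial derivatives, and $\gamma/\sigma$ is extended smoothly to $\gamma=0$. We have $0\le p\le\gamma\le\sigma$, and direct differentiation gives
\begin{equation}\label{ids}
p_\gamma=1-\sigma,\qquad k_\gamma=2p-\gamma,\qquad m_\gamma=1+\frac{sk}{p^2}\ge1,\qquad Z_\gamma=\frac{2p}s+\frac{2k}p-\frac\gamma\sigma .
\end{equation}
Since $m(g(s),s)=0$, we also have
\begin{equation}\label{hids}
h_{\gamma\gamma}\ge\frac1s,\qquad h\ge\frac{(\gamma-g)^2}{2s},\qquad h_s=-\frac{\gamma^2-g^2}{2s^2}.
\end{equation}

\begin{lemma}\label{lem:calib}
For every smooth function $\Gamma(s)$ with values in $[0,1)$,
\[
m\Gamma_{ss}-sh_s\le\frac d{ds}\big(m\Gamma_s-Z\big),
\]
where $m$, $h_s$ and $Z$ are evaluated at $(\Gamma(s),s)$.
\end{lemma}

\begin{proof}
Put $P=p/s$. By the chain rule, the right side minus the left side equals
\[
m_\gamma(\Gamma_s-P)^2+W,\qquad W(\gamma,s)=sh_s-Z_s-m_\gamma P^2 .
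\]
It suffices to show that $W\ge0$. On the curve $\gamma=g(s)$ we have $\sigma=s$, $P=g'(s)$ and $h_s=0$. Differentiating $m=0$ and $Z=0$ along this curve gives $m_\gamma P+m_s=0$ and $Z_s=-Z_\gamma P=-m_\gamma P^2$. So $W=0$ on the curve. In general $m_\gamma P^2=p^2/s^2+k/s$, and \eqref{ids} and \eqref{hids} give
\[
W_\gamma=-\frac\gamma s+\frac{2p}{s^2}-\frac{2p(1-\sigma)}{s^2}-\frac{2p-\gamma}s=\frac{2p(\sigma-s)}{s^2}.
\]
This has the sign of $\gamma-g(s)$, so $W\ge0$.
\end{proof}

Define the energy density
\[
\mathcal E=\frac12|\bar u|^2+\frac{a^2}{4t}h(\Gamma,s).
\]
By \eqref{hids}, $\mathcal E\ge\frac12|v|^2$. We have $(\partial_t+\bar u\cdot\nabla)s=-s/t+2su^r/r$, and
\[
\frac{a^2}{4t}h_s\,\frac{2su^r}r=-a^2r^{-3}(\Gamma^2-g^2)u^r .
\]
This cancels the work of the centrifugal force in \eqref{mer}. Using \eqref{Gam}, we obtain
\begin{equation}\label{local}
(\partial_t+\bar u\cdot\nabla)\mathcal E+\nabla\cdot(\Pi\bar u)=\bar u\cdot\Delta\bar u+\frac{a^2}{4t}h_\gamma\Gamma_{zz}+\frac{a^2}{4t^2}\big(m\Gamma_{ss}-sh_s-h\big).
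\end{equation}

Fix a smooth axisymmetric weight $\rho$, comparable to $\brak y^{-2}$, with $|\nabla\rho|+|\nabla^2\rho|\lesssim\rho$ and with $\partial_r\rho=0$ for $r\le1$. Set
\[
E_1=\frac12\int\rho|\bar u|^2dy,\qquad E_2=\frac{a^2}{4t}\int\rho\,h(\Gamma,s)\,dy,\qquad E=E_1+E_2 .
\]

\begin{lemma}\label{lem:energy}
We have $E_2\lesssim1$ and
\[
E'+\|\nabla\bar u\|_{L^2(\rho)}^2+\frac{E_2}t\le Ct^{-1/2}E+Ce^{-1/(4\sqrt t)} .
\]
\end{lemma}

\begin{proof}
In the range $\gamma\lesssim s$, both $h_\gamma=\gamma/s-\gamma/\sigma$ and $Z_\gamma$ are bounded. By Lemma \ref{lem:Gam}, $h+|Z|\lesssim|\Gamma-g|\lesssim\min(s,e^{-r/\sqrt t})$. This gives $E_2\lesssim1$. Since also $|m|\lesssim s$, the flux $\mathcal F=m\Gamma_s-Z$ vanishes at $s=0$ and is $O(e^{-r/(3\sqrt t)})$.

The bound $N(v)<\infty$ gives $v(t)\in L^1(\rho)$, and all derivatives of $v(t)$ are bounded. As $\rho$ is a Muckenhoupt $A_2$ weight on $\R^3$, we have
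\begin{equation}\label{press}
\|\Pi\|_{L^2(\rho)}\lesssim t^{-1/2}\|v\|_{L^2(\rho)}.
\end{equation}
These facts and Lemma \ref{lem:Gam} allow us to integrate \eqref{local} against $\rho$ and to integrate by parts.

The transport and pressure terms contribute $O(t^{-1/2}E)$. We write $\bar u\cdot\Delta\bar u=\frac12\Delta|\bar u|^2-|\nabla\bar u|^2$, and we use $h_\gamma\Gamma_{zz}\le\partial_z^2\big(h(\Gamma,s)\big)$, which holds by convexity. Moving the second derivatives onto $\rho$ produces $O(E)$. The term $-h$ produces $-E_2/t$. Finally, $dy=2t\,ds\,d\theta\,dz$, so by Lemma \ref{lem:calib} the remaining terms contribute at most
\[
-\frac{a^2}{2t}\int\mathcal F\,\frac{\partial_r\rho}r\,dy .
\]
The integrand is supported in $\{r\ge1\}$, so this is $O(e^{-1/(4\sqrt t)})$.
\end{proof}

\subsection{Step 4: Rigidity}

\begin{proof}[Proof of Theorem \ref{thm2} for $c_2=0$]
We first estimate $E_1$. For fixed $t$ write
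\[
\bar u=\int_0^\infty j_\nu\,d\nu,\qquad j_\nu=-\Delta e^{\nu\Delta}\bar u=\nabla\times e^{\nu\Delta}(\omega^\theta e_\theta).
\]
Since $|\bar u|\le|v|$, the first expression gives $\|j_\nu\|_\infty\lesssim\nu^{-1}[v]_{\sqrt\nu}\lesssim\nu^{-1}t^{1/4}(\nu+t)^{-3/4}$. The second gives $\int\rho|j_\nu|\lesssim\mn{j_\nu}\lesssim\nu^{-1/2}$. Hence
\[
\|j_\nu\|_{L^2(\rho)}\lesssim\nu^{-3/4}t^{1/8}(\nu+t)^{-3/8}.
\]
Integrating in $\nu$ gives $E_1\lesssim1$. For $\nu\le1$ we also have $\|j_\nu\|_{L^2(\rho)}\lesssim\nu^{-1/2}\|\nabla\bar u\|_{L^2(\rho)}$. Splitting the integral at $\nu=Lt$, we get
\begin{equation}\label{GN}
E_1^{1/2}\lesssim(Lt)^{1/2}\|\nabla\bar u\|_{L^2(\rho)}+L^{-1/8},\qquad1\le L\le1/t .
\end{equation}

Since $E$ is bounded, Lemma \ref{lem:energy} gives
\[
\int_0^1\big(t\|\nabla\bar u\|_{L^2(\rho)}^2+E_2\big)\frac{dt}t<\infty .
\]
The expression in parentheses therefore tends to zero along a sequence $t_n\to0$. By \eqref{GN}, with $L$ arbitrarily large, $E(t_n)\to0$. Gr\"onwall's inequality from time $t_n$ then yields
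\[
\|v(t)\|_{L^2(\rho)}^2\le2E(t)\lesssim e^{-1/(4\sqrt t)} .
\]
On the other hand, $\partial_tv+u\cdot\nabla v+v\cdot\nabla u^g+\nabla\Pi=\Delta v$. The ordinary energy estimate, with \eqref{press} and $|\nabla u^g|\lesssim1/t$, shows that $t^{-C}\|v(t)\|_{L^2(\rho)}^2$ is nonincreasing for some $C$. Its limit at $t=0$ is zero, so $v=0$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

We smooth the datum and apply Proposition \ref{prop:prop}. Let $A=A_2(\Lambda)$, and let $\delta>0$ be a number to be chosen below.

For $d\le R/2$, let $\omega_0^d$ be the convolution of $\omega_0$ with a standard mollifier supported in $B_d(0)$. Then $\mn{\omega_0^d}\le\Lambda$. If $\ell\ge d$, we have $|\omega_0^d\times e|(B_\ell(y))\le|\omega_0\times e|(B_{2\ell}(y))$. If $\ell\le d$, we have $|\omega_0^d\times e|\le Cd^{-3}|\omega_0\times e|(B_{2d}(y))$ pointwise on $B_\ell(y)$. Hence
\[
\beta_{R/2}(\omega_0^d)\le C_2\beta_R(\omega_0)
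\]
for an absolute constant $C_2\ge4$. Set $\eps=\eps_2(\Lambda,\delta)/C_2$.

By Lemma \ref{lem:pot}, the velocity $K*\omega_0^d$ is bounded together with its derivatives. It therefore generates a bounded solution $u^d$ of \eqref{mild} on a maximal time interval. As long as $u^d$ is bounded, the linear equation for its vorticity is well posed in $L^\infty$ and in $L^\infty\cap M^{3/2}$, so $\omega^d$ stays in $M^{3/2}$. Gr\"onwall's inequality in \eqref{mild} gives $[u^d(t)]_\ell\to0$ as $\ell\to\infty$, so $u^d=K*\omega^d$. Thus $u^d$ is regular, and Proposition \ref{prop:prop} applies. It shows that $u^d$ exists up to time $\eps R^2$, with bounds independent of $d$.

By Lemma \ref{lem:cpt}, with a diagonal argument if $R=\infty$, a subsequence converges as $d\to0$ to a regular solution with datum $\omega_0$. The limit satisfies the first two bounds of the theorem and $b_{\sqrt t}(\omega(t))\le\delta$. Since $|\omega|\lesssim1/t$, for $\ell\le\sqrt t$ we have
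\[
b_\ell(\omega(t))\le\min\big(\delta\sqrt t/\ell,\ C(\Lambda)\ell^2/t\big)\le C(\Lambda)^{1/3}\delta^{2/3}.
\]
We choose $\delta$ so that the right side is at most $\theta$.

Finally, suppose that $\beta_\ell(\omega_0)\to0$. Given $\delta'>0$, Proposition \ref{prop:prop} applies to the same approximations with $\delta'$ in place of $\delta$ and a smaller $R$, once $d$ is small. So $b_{\sqrt t}(\omega(t))\le\delta'$ for small $t$, and the last display gives $\beta_{\sqrt t}(\omega(t))\to0$. \qed

\end{document}
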